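\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{fullpage}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Ecal}{\mathcal{E}}
\newcommand{\Ncal}{\mathcal{N}}
\newcommand{\PM}{\mathcal{PM}}
\newcommand{\gbar}{\bar{g}}
\newcommand{\Sbar}{\bar{S}}
\newcommand{\gab}{\bar{\gamma}}
\newcommand{\nhat}{\widehat{\nabla}}
\newcommand{\Dhat}{\widehat{D}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\abs}[1]{\left\lvert#1\right\rvert}
\newcommand{\norm}[1]{\left\|#1\right\|}

\title{The least energy of anti-de Sitter slices with nearly round conformal boundary}
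\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Every metric close to the round one on the $(n-1)$-sphere is the spatial conformal boundary of a static vacuum spacetime with negative cosmological constant. We prove, for all $n \geq 3$, that this spacetime is the ground state: its static slice is the unique minimizer of the energy among spin manifolds with the same asymptotics and scalar curvature at least $-n(n-1)$. The competitors may have horizons and need not resemble the static slice in geometry or topology. The static metric gives an upper bound for the least energy, and an equal lower bound comes from a calibration, in which a matrix of Witten spinors determines a map from the competitor to the static slice. The result applies to maximal initial data of nonnegative energy density. Our argument does not reach non-maximal data or boundary metrics far from round.
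\end{abstract}

\maketitle

\section{Introduction}

Once an energy has been assigned to gravitational fields with given asymptotics, one wants to know which field has the least. When the cosmological constant is negative, the asymptotics include a conformal boundary $(\R \times \Sigma,-dt^2+h)$, and the answer depends on $h$. For the round sphere the minimizer is anti-de Sitter space, by the hyperbolic positive mass theorem (\cite{MinOo}, \cite{AD}, \cite{Wang}, \cite{CH}, and without spinors \cite{CD}, \cite{HJM}). For flat tori it is the soliton proposed by Horowitz and Myers (\cite{HM}), as Brendle and Hung have shown in low dimensions (\cite{BH}). For nonround metrics on the sphere, Anderson, Chru\'sciel, and Delay (\cite{ACD}, \cite{ACD2}) have constructed static vacuum solutions. These are commonly taken to be the ground states, and in holography their energy is read as the vacuum energy of the boundary theory (see for example \cite{HW}). To our knowledge, however, the minimizing property has not been proved for any nonround $h$ on the sphere.

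Witten's argument (\cite{Witten}) does not settle the matter. In its usual form it needs conformal Killing spinors on the boundary (\cite{CS}), and it is sharp only on metrics carrying Killing spinors. Chru\'sciel and Wutte (\cite{CW}) have recently obtained positivity of a weighted holographic energy in four spacetime dimensions, but that is a different functional from the energy conjugate to $\partial_t$. For the analogous problem of Bartnik, with vanishing cosmological constant, An and Huang (\cite{AH}) prove that nearly Euclidean static metrics minimize mass among nearby competitors. Here we prove the ground state property for all $h$ near the round metric, with no closeness assumption on the competitors.

To make this precise fix $n \geq 3$ and $\alpha \in (0,1)$. Let $\overline{N} \subset \R^{n+1}$ be the closed upper unit hemisphere, with interior $N$, round metric $\sigma_0$, and height function $x_0$, so that $x_0^{-2}\sigma_0$ is the hyperbolic metric. Let $\sigma$ be a metric and $x$ a function, both $C^{2,\alpha}$ on $\overline{N}$ and smooth on $N$, with $x>0$ on $N$ and $x=0$ on $\partial N$. We call
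\begin{equation}
\gbar:=x^{-2}\sigma, \qquad V:=x^{-1}
\end{equation}
a \emph{static vacuum filling} of $h:=\sigma|_{\partial N}$ if
\begin{equation}
\label{static}
\nabla^2V=V\left(\Ric[\gbar]+n\gbar\right) \quad \mbox{and} \quad \Delta V=nV,
\end{equation}
the derivatives being those of $\gbar$. Equivalently, $-V^2dt^2+\gbar$ is Einstein with constant $-n$. Its conformal boundary is $-dt^2+h$. We say that the filling is \emph{$\epsilon$-round} if
\begin{equation}
\label{round}
\norm{\sigma-\sigma_0}_{C^{2,\alpha}(\overline{N})}+\norm{x-x_0}_{C^{2,\alpha}(\overline{N})} \leq \epsilon.
\end{equation}

Given a filling, let $\PM[\gbar]$ be the class of smooth connected spin Riemannian $n$-manifolds $(M,g)$, possibly with compact boundary, having the following three properties. First, the complement of a compact subset of $M$ is identified with $\{V>r_0\} \subset N$ for some $r_0$, and there $\eta:=g-\gbar$ satisfies
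\begin{equation}
\label{decay}
\abs{\eta}+\abs{\nabla \eta}+\abs{\nabla^2\eta}=O(V^{-\tau}) \quad \mbox{for some } \tau>n/2.
\end{equation}
Second, the scalar curvature satisfies $R[g] \geq -n(n-1)$. Third, the mean curvature $H$ of $\partial M$, taken to be the divergence along $\partial M$ of the unit normal pointing into $M$, is at most $n-1$. In particular minimal boundaries are allowed. The \emph{energy} of $g$ relative to the filling (\cite{CH}) is
\begin{equation}
\label{energy}
\Ecal[g]:=\frac{1}{2(n-1)\omega_{n-1}}\lim_{r \to \infty}\int_{\{V=r\}} \mathbb{U}(\nu),
\qquad
\mathbb{U}:=V(\dv \eta-d\tr \eta)+(\tr \eta)\,dV-\eta(\nabla V,\cdot),
\end{equation}
where $\omega_{n-1}$ is the area of the unit $(n-1)$-sphere and $\nu$ is the outward unit normal. In (\ref{decay}) and (\ref{energy}) all operations refer to $\gbar$. By (\ref{static}), the divergence of $\mathbb{U}$ differs from $V(R[g]+n(n-1))$ by an integrable term of size $O(V^{1-2\tau})$, so the limit exists in $(-\infty,\infty]$. Since $\Ecal[\gbar]=0$, the ground state property is the assertion that $\Ecal \geq 0$.

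\begin{theorem}
\label{mainthm}
There exists $\epsilon=\epsilon(n,\alpha)>0$ such that for every $\epsilon$-round static vacuum filling $(\gbar,V)$ and every $(M,g) \in \PM[\gbar]$ we have
\begin{equation}
\Ecal[g] \geq 0.
\end{equation}
If equality holds, then $\partial M$ is empty and $(M,g)$ is isometric to $(N,\gbar)$.
\end{theorem}

In particular a boundaryless member of $\PM[\gbar]$ that agrees with $\gbar$ near infinity is isometric to $(N,\gbar)$, which extends Min-Oo's rigidity theorem (\cite{MinOo}) to these nonhyperbolic backgrounds. Combining the theorem with the known existence theory for fillings, we obtain the following statement about initial data.

\begin{cor}
\label{maincor}
Every smooth metric $h$ on $S^{n-1}$ sufficiently close in $C^{2,\alpha}$ to the unit round metric has a static vacuum filling $(\gbar,V)$ with the following property. Let $(M,g,k)$ be a connected spin initial data set without boundary, asymptotic to $\gbar$ as in (\ref{decay}), with $\tr_gk=0$ and with energy density
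\begin{equation}
\mu:=\tfrac{1}{2}\left(R[g]+n(n-1)-\abs{k}^2\right) \geq 0.
\end{equation}
Then $\Ecal[g] \geq 0$, with equality only if $k=0$, $\mu=0$, and $(M,g)$ is isometric to $(N,\gbar)$.
\end{cor}

In the physical dimension $n=3$ the spin condition is just orientability. We do not remove it for $n \geq 4$, nor do we treat data with $\tr_gk \neq 0$. The smallness assumption is essential to our estimates, but it concerns only the background.

In outline the proof resembles Wiygul's study \cite{Wiygul} of the Bartnik-Bray mass of nearly round spheres. There an infimum of masses is trapped between the mass of a static vacuum metric, obtained by perturbing the round model, and a lower bound valid for all competitors. In our setting the boundary is at infinity. The lower bound in \cite{Wiygul} is the Hawking mass, which meets the static mass only to first order in the perturbation. To close the gap entirely we build the lower bound out of the static metric itself.

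Another feature of \cite{Wiygul} is that the boundary data are fitted by a diffeomorphism together with a single solution of a linear equation. We likewise let a linear equation choose the comparison map. On a competitor $M$ we solve the ordinary Witten equation for a matrix $\phi$ of spinors, and we factor $\phi=\Psi\,F(\Phi)$. Here $F$ is the corresponding matrix on $N$, and $\Phi: M \to N$ is fixed by a balancing condition on $\Psi$. The Witten identity for $\Psi$ has error terms coming from the curvature of $\gbar$. Because of (\ref{static}), those which are linear in the failure of $\Phi$ to be an isometry cancel. The rest are quadratic with a small coefficient, and the balancing condition lets us absorb them, with no bound on $d\Phi$. Twisting by the pulled-back spinor bundle of a model is the device of Llarull (\cite{Llarull}) and Goette and Semmelmann (\cite{GS}), who are given the map and assume it to be area-nonincreasing. Our choice of $\Phi$ is in the spirit of the barycenter constructions of \cite{DE} and \cite{BCG}.

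Section 2 establishes the resulting pointwise inequality, and Section 3 integrates it to prove Theorem \ref{mainthm} and Corollary \ref{maincor}. Two routine spinor computations are deferred to the appendices.

\section{The static vacuum filling and its calibration}

Throughout, $C$ denotes a constant depending only on $n$ and $\alpha$, and $\epsilon$ is small in terms of these. Repeated indices are summed and refer to orthonormal frames, $\{e_j\}$ on $M$ and $\{f_a\}$ on $N$. The letter $i$ is reserved for $\sqrt{-1}$.

We take as spinor module the complexified Clifford algebra acting on itself. It has dimension $d=2^n$ and is a sum of irreducible modules, and every nontrivial Clifford monomial acts on it with zero trace. Write $S$ and $\Sbar$ for the resulting Hermitian bundles over $(M,g)$ and $(N,\gbar)$, and $\gamma$ and $\gab$ for their Clifford multiplications. These are skew-adjoint, with $\gamma(X)^2=-\abs{X}^2$. We abbreviate $\gamma_j:=\gamma(e_j)$, $\gab_a:=\gab(f_a)$, and $\gamma_{jk}:=\gamma_j\gamma_k+\delta_{jk}$. On $S$, and in the same way on $\Sbar$, we set
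\begin{equation}
\nhat_X:=\nabla_X+\tfrac{i}{2}\gamma(X)
\quad \mbox{and} \quad
\Dhat:=\gamma_j\nhat_j=D-\tfrac{in}{2},
\end{equation}
where $D$ is the Dirac operator.

Let $W$ be the curvature tensor of $\gbar$ minus the algebraic curvature tensor of constant sectional curvature $-1$. Its Ricci contraction is $T:=\Ric[\gbar]+(n-1)\gbar$, and (\ref{static}) says that
\begin{equation}
\label{static2}
\nabla^2V-V\gbar=VT \quad \mbox{and} \quad \tr T=0.
\end{equation}
The curvature of $\nhat$ on $\Sbar$ is the skew-adjoint endomorphism $W_{ab}:=\frac{1}{4}\langle W(f_a,f_b)f_c,f_{c'}\rangle \gab_c\gab_{c'}$, and the first Bianchi identity gives the familiar formula
\begin{equation}
\label{ricid}
\gab_bW_{ab}=-\tfrac{1}{2}T_{ab}\gab_b.
\end{equation}
Finally we put
\begin{equation}
w:=\nabla V, \qquad u:=V^2-\abs{w}^2, \qquad K:=V-i\gab(w).
\end{equation}
Thus $K$ is a self-adjoint endomorphism of $\Sbar$ with eigenvalues $V \pm \abs{w}$. In hyperbolic space $K=FF^*$ for a frame $F$ of $\nhat$-parallel spinors. Our first lemma provides a substitute for this frame. It is the only place where (\ref{round}) is used quantitatively.

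\begin{lemma}
\label{frame}
Let $(\gbar,V)$ be an $\epsilon$-round static vacuum filling. Then

(i) $\abs{W} \leq C\epsilon x^2$ and $\abs{u-1} \leq C\epsilon$; in particular $\abs{w}<V$, $K \geq x/4$, and $(N,\gbar)$ is a Hadamard manifold; and

(ii) there is a smooth section $F$ of $\Hom(\C^d,\Sbar)$ such that
\begin{equation}
\Dhat F=0, \qquad \lvert \nhat F \rvert \leq C\epsilon x^{1/2},
\end{equation}
and all singular values of $K^{-1/2}F$ lie in $[1/2,2]$.
\end{lemma}

\begin{proof}
\textbf{(i)} The metric $V^2dt^2+\gbar=x^{-2}(dt^2+\sigma)$ is Einstein with constant $-n$ and has totally geodesic $t$-slices, so $W$ is the restriction of its Weyl tensor to a slice. Since $dt^2+\sigma_0$ is conformally flat, conformal invariance of the Weyl tensor gives $\abs{W} \leq C\epsilon x^2$. Next, $R[\gbar]=-n(n-1)$ and $\Delta V=nV$, so the scalar curvature of $\sigma=V^{-2}\gbar$ is
\[
V^2R[\gbar]+2(n-1)V\Delta V-n(n-1)\abs{w}^2=n(n-1)u.
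\]
Hence $\norm{u-1}_{C^{0,\alpha}(\overline{N})} \leq C\epsilon$, and $V-\abs{w}=u/(V+\abs{w}) \geq x/4$. Also $N$ is complete and simply connected, with sectional curvatures $-1+O(\epsilon)$.

\textbf{(ii)} Identify $\Sbar$ isometrically with the spinor bundle of $\sigma$, and the latter with that of $\sigma_0$ (as in Appendix \ref{bdyapp}). Let $U$ be a unitary frame which is $\sigma_0$-parallel along the geodesics issuing from the pole; it is smooth on $\overline{N}$. Define
\[
F_0:=(2V+2)^{-1/2}(K+1)U.
\]
In the hyperbolic case, with $s$ the distance from the pole, $F_0=\exp\left(-\frac{is}{2}\gab(\partial_s)\right)U$. This frame is radially parallel for the flat connection $\nhat$, so $\nhat F_0=0$ in that case.

In general write $\gamma^\sigma=x\gab$ for Clifford multiplication in the metric $\sigma$, and set $\kappa:=i\gamma^\sigma(\nabla^\sigma x)$. Then $K=x^{-1}(1+\kappa)$ and $\kappa^2=1-x^2u$. Moreover $F_0=x^{-1/2}\chi$, where $\chi:=(2+2x)^{-1/2}(1+x+\kappa)U$. By the conformal transformation law for the spin connection,
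\[
\nhat_XF_0=x^{-1/2}\Theta(X),
\qquad
\Theta(X):=\nabla^\sigma_X\chi+\frac{i}{2x}\gamma^\sigma(X)(1-\kappa)\chi.
\]
Since $(1-\kappa)(1+x+\kappa)=x(1+xu-\kappa)$, the factor $x^{-1}$ in $\Theta$ cancels. Thus $\Theta$ depends smoothly, up to $\partial N$, on $u$, the $1$-jet of $\sigma$, and the $2$-jet of $x$. It vanishes in the hyperbolic case, so $\norm{\Theta}_{C^{0,\alpha}(\overline{N})} \leq C\epsilon$. A $\gbar$-unit vector has $\sigma$-length $x$. It follows that on each $\gbar$-ball of unit radius the $C^{0,\alpha}$ norm of $\nhat F_0$, measured with $\gbar$, is at most $C\epsilon x^{1/2}$.

Now $\Dhat\left(D+\frac{in}{2}\right)=D^2+\frac{n^2}{4}=\nabla^*\nabla+\frac{n}{4}$ by the Lichnerowicz formula, and
\[
\left(-\Delta+\tfrac{n}{4}\right)V^{-1/2}=\tfrac{3}{4}\left(n-V^{-2}\abs{w}^2\right)V^{-1/2} \geq V^{-1/2}.
\]
Solve $\left(\nabla^*\nabla+\frac{n}{4}\right)\xi=-\Dhat F_0$ with zero Dirichlet data on the domains $\{V \leq r\}$. Kato's inequality and the maximum principle give $\abs{\xi} \leq C\epsilon x^{1/2}$ independently of $r$, so in the limit we get a smooth solution on $N$ with the same bound. By (\ref{round}) the interior Schauder estimates hold uniformly on unit balls, whence $\abs{\nabla \xi}+\abs{\nabla^2\xi} \leq C\epsilon x^{1/2}$. Then $F:=F_0+\left(D+\frac{in}{2}\right)\xi$ satisfies $\Dhat F=0$ and $\lvert \nhat F\rvert+\abs{F-F_0} \leq C\epsilon x^{1/2}$. Last, $K^2=2VK-u$ gives
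\[
F_0F_0^*=K+\frac{1-u}{2V+2}.
\]
Since $K \geq x/4$, the singular values of $K^{-1/2}F_0$, and so of $K^{-1/2}F$, are $1+O(\epsilon)$.
\end{proof}

We define $A(X):=(\nhat_XF)F^{-1}$ and $A_a:=A(f_a)$. By the lemma
\begin{equation}
\label{Aest}
\gab_aA_a=0, \qquad \abs{A} \leq C\epsilon, \qquad \lvert A_aK^{1/2} \rvert \leq C\epsilon x^{1/2}.
\end{equation}
For linear maps $P,P'$ from a fiber of $\Sbar$ to a Hermitian vector space we write
\[
(P,P'):=\operatorname{Re}\tr(PP'^*) \quad \mbox{and} \quad (P,P')_K:=(PK,P'),
\]
with norms $\abs{P}$ and $\abs{P}_K$. Thus $\abs{P}_K^2 \geq \frac{x}{4}\abs{P}^2$, and $\abs{P}_K$ agrees with $\abs{PF}$ up to a factor of $2$. The next lemma assigns a point of $N$ to each injective matrix.

\begin{lemma}
\label{center}
Let $\phi$ be an injective linear map from $\C^d$ to a Hermitian vector space. There is exactly one point $y \in N$ at which $\Psi:=\phi F(y)^{-1}$ satisfies the balancing condition
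\begin{equation}
\label{balance}
(i\Psi\gab(X),\Psi)=0 \quad \mbox{for all } X \in T_yN.
\end{equation}
This point is a smooth function of the positive definite matrix $\phi^*\phi$. If $\phi=IF(y_0)$ for an isometric linear map $I$, then $y=y_0$.
\end{lemma}

\begin{proof}
Letting $y$ vary, the left-hand side of (\ref{balance}) defines a $1$-form $\beta$ on $N$, which depends on $\phi$ only through $\phi^*\phi$. Since $\nabla_X\Psi=\Psi\left(\frac{i}{2}\gab(X)-A(X)\right)$, we have
\[
(\nabla_X\beta)(X)=\abs{X}^2\abs{\Psi}^2-2(i\Psi A(X)\gab(X),\Psi) \geq \tfrac{1}{2}\abs{X}^2\abs{\Psi}^2.
\]
The smaller eigenvalue of $K$ is bounded above, so $\abs{F^{-1}}$, and hence $\abs{\Psi}$, has a positive lower bound on $N$. Therefore $\beta(c')$ increases at a definite rate along every unit-speed geodesic $c$. It follows that $\beta$ points outward on large geodesic spheres and so has a zero. The zero is unique, because any two points are joined by a geodesic. It is also nondegenerate, so the implicit function theorem gives smoothness. The last claim holds because $\tr \gab(X)=0$.
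\end{proof}

Now let $(M,g)$ be any spin Riemannian $n$-manifold, let $m \geq 1$, and let $\phi$ be a smooth, everywhere injective section of $\Hom(\C^d,S^{\oplus m})$. No constant below depends on $m$. Lemma \ref{center} yields a smooth map $\Phi: M \to N$ and a section
\begin{equation}
\Psi:=\phi\,F(\Phi)^{-1} \quad \mbox{of} \quad \Hom(\Phi^*\Sbar,S^{\oplus m})
\end{equation}
satisfying (\ref{balance}) at every point. From now on all objects defined on $N$, including $x$, are evaluated at $\Phi$. We measure the failure of $\Psi$ to intertwine the two Clifford multiplications by
\begin{equation}
Y_j:=\gamma_j\Psi-\Psi\gab(d\Phi\,e_j)
\quad \mbox{and} \quad
Z_a:=\Psi_a-\Psi\gab_a,
\quad \mbox{where } \Psi_a:=\gamma(d\Phi^*f_a)\Psi
\end{equation}
and $d\Phi^*$ is the adjoint of $d\Phi$. We also set $\pi_a:=(iZ_a,\Psi)$, which equals $(i\Psi_a,\Psi)$ by (\ref{balance}). The following lemma is pure linear algebra.

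\begin{lemma}
\label{algebra}
At each point of $M$,

(i) $\abs{Y}=\abs{Z}$, and if $Z=0$ then $d\Phi$ is an isometry;

(ii) $\abs{\pi} \leq (n+3)^{-1/2}\abs{Z}^2$; and

(iii) $\abs{(\Psi_bW_{ab},\Psi_a)_K+VT_{ab}(\Psi\gab_a,Z_b)} \leq CV\abs{W}\abs{Z}^2$.
\end{lemma}

\begin{proof}
\textbf{(i)} In this item and the next, indices are not summed. Choose the frames so that $d\Phi\,e_a=\lambda_af_a$ with $\lambda_a \geq 0$. Let $l_a$ be left multiplication by $\gamma_a$ and $r_a$ right multiplication by $\gab_a$. These operators are skew-adjoint with square $-1$. Distinct $l$'s anticommute, as do distinct $r$'s, and each $l$ commutes with each $r$. We have
\[
Z_a=(\lambda_al_a-r_a)\Psi \quad \mbox{and} \quad Y_a=(l_a-\lambda_ar_a)\Psi.
\]
For fixed $a$ split $\Psi=\Psi^++\Psi^-$ into eigenvectors of the self-adjoint involution $-l_ar_a$, so that $r_a\Psi^\pm=\pm l_a\Psi^\pm$. Then
\begin{equation}
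\label{za}
\abs{Z_a}^2=\abs{Y_a}^2=(1-\lambda_a)^2\abs{\Psi^+}^2+(1+\lambda_a)^2\abs{\Psi^-}^2.
\end{equation}
Since $\Psi \neq 0$, this proves (i).

\textbf{(ii)} By (\ref{balance}),
\[
\pi_a=\lambda_a(i(l_a-r_a)\Psi,\Psi)=2\lambda_a(il_a\Psi^-,\Psi^-),
\]
so (\ref{za}) gives $\abs{\pi_a} \leq \frac{1}{2}\abs{Z_a}^2$. Next, for $b \neq a$ the self-adjoint operators $i(\lambda_al_a-r_a)$ and $l_br_b$ anticommute, so $(iZ_a,l_br_b\Psi)=0$. As $\Psi=-l_bY_b-\lambda_bl_br_b\Psi$, we get $\abs{\pi_a} \leq \abs{Z_a}\abs{Z_b}$. Adding the squares of these bounds,
\[
\big(4+(n-1)\big)\pi_a^2 \leq \abs{Z_a}^4+\sum_{b \neq a}\abs{Z_a}^2\abs{Z_b}^2=\abs{Z_a}^2\abs{Z}^2.
\]
Summing over $a$ proves (ii).

\textbf{(iii)} We treat the two terms of $K=V-i\gab(w)$ separately. Substituting $\Psi_a=\Psi\gab_a+Z_a$ and using (\ref{ricid}) and $\tr T=0$, we find
\[
(\Psi_bW_{ab},\Psi_a)=(Z_bW_{ab},Z_a)-T_{ab}(\Psi\gab_a,Z_b).
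\]
It therefore remains to show that
\[
G:=(i\Psi_bW_{ab}\gab(w),\Psi_a)
\]
is bounded by $CV\abs{W}\abs{Z}^2$.

First note that for all $a$, $b$, and $X$
\begin{equation}
\label{vecdrop}
(i\Psi_b\gab(X),\Psi_a)=0.
\end{equation}
Indeed $\gamma(d\Phi^*f_a)\gamma(d\Phi^*f_b)$ is the sum of a real scalar and a skew-adjoint operator. The scalar contributes nothing by (\ref{balance}). The skew-adjoint part contributes nothing because it commutes with right multiplication by $i\gab(X)$, which is self-adjoint. The commutator of $W_{ab}$ and $\gab(w)$ is Clifford multiplication by a vector. By (\ref{vecdrop}), then, we may replace $W_{ab}\gab(w)$ in $G$ by
\[
q_{ab}:=\tfrac{1}{2}\left(W_{ab}\gab(w)+\gab(w)W_{ab}\right)+v_{abc}\gab_c
\]
for any real tensor $v$. If $v$ is symmetric in $a$ and $b$, then $(iq_{ab})^*=iq_{ba}$.

By (\ref{ricid}),
\[
\tfrac{1}{2}\gab_b\left(W_{ab}\gab(w)+\gab(w)W_{ab}\right)=t_{abc}\gab_b\gab_c,
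\qquad
t_{abc}:=-\tfrac{1}{4}\left(T_{ab}w_c-T_{ac}w_b+\langle W(f_a,w)f_b,f_c\rangle\right).
\]
The tensor $t$ is antisymmetric in $b$ and $c$ and has vanishing cyclic sum. Consequently the choice $v_{abc}:=-\frac{2}{3}(t_{abc}+t_{bac})$ satisfies $\frac{1}{2}(v_{abc}-v_{acb})=-t_{abc}$. With this choice $\gab_bq_{ab}$ is the real scalar $s_a:=-v_{abb}$. Substituting $\Psi_a=\Psi\gab_a+Z_a$ once more,
\[
G=(iZ_bq_{ab},Z_a)+2s_a(i\Psi,Z_a)+s_a(i\Psi,\Psi\gab_a)=(iZ_bq_{ab},Z_a)-2s_a\pi_a,
\]
where we have used (\ref{balance}). Since $\abs{q}+\abs{s} \leq CV\abs{W}$, item (ii) finishes the proof.
\end{proof}

The bundle $\Hom(\Phi^*\Sbar,S^{\oplus m})$ carries the unitary connection $\nabla$ induced by the two spin connections, and also the connection induced by the two connections $\nhat$, namely
\begin{equation}
\label{nhatPsi}
\nhat_j\Psi=\nabla_j\Psi+\tfrac{i}{2}Y_j.
\end{equation}
We again write $\Dhat=\gamma_j\nhat_j$, and we define vector fields on $M$ by
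\begin{equation}
B_j:=(\gamma_{jk}\nhat_k\Psi,\Psi)_K, \qquad J_j:=(i\gamma_j\Psi,\Psi), \qquad Q:=B-\tfrac{1}{8}xJ.
\end{equation}
The field $Q$ is our calibration.

\begin{prop}
\label{calib}
If $\epsilon$ is sufficiently small, then for every $(M,g)$ and $\phi$ as above
\begin{equation}
\dv Q \geq \frac{1}{4}\big(R[g]+n(n-1)\big)\abs{\Psi}_K^2+\frac{x}{200}\left(\abs{\nabla \Psi}^2+\abs{Z}^2\right)-C\lvert \Dhat \phi \rvert^2.
\end{equation}
\end{prop}

\begin{proof}
Put $\Ncal(X):=-iV\gab(TX)$ and $\Ncal_a:=\Ncal(f_a)$. The Witten identity, derived in Appendix \ref{witapp}, reads
\begin{equation}
\label{witten}
\begin{aligned}
\dv B={}&\lvert \nhat \Psi \rvert_K^2-\lvert \Dhat \Psi \rvert_K^2+\tfrac{1}{4}\big(R[g]+n(n-1)\big)\abs{\Psi}_K^2 \\
&+\tfrac{1}{2}(\Psi_bW_{ab},\Psi_a)_K+(\nhat_j\Psi\,\Ncal(d\Phi\,e_j),\Psi)-(\Dhat \Psi,Z_a\Ncal_a).
\end{aligned}
\end{equation}
Differentiating (\ref{balance}) along $M$ gives
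\begin{equation}
\label{dbalance}
(i\nabla_j\Psi\,\gab(X),\Psi)=0 \quad \mbox{for all $j$ and $X$}.
\end{equation}

We begin with the second line of (\ref{witten}). By (\ref{nhatPsi}), (\ref{dbalance}), and $\tr T=0$,
\[
\begin{aligned}
(\nhat_j\Psi\,\Ncal(d\Phi\,e_j),\Psi)
&=\tfrac{1}{2}V(Y_j\gab(Td\Phi\,e_j),\Psi)
=\tfrac{1}{2}VT_{ab}\big[(\Psi_a,\Psi_b)-(\Psi_a,\Psi\gab_b)\big] \\
&=\tfrac{1}{2}VT_{ab}(\Psi\gab_a,Z_b)+\tfrac{1}{2}VT_{ab}(Z_a,Z_b).
\end{aligned}
\]
The term linear in $Z$ is exactly the one required in Lemma \ref{algebra}(iii). Since $V\abs{W} \leq C\epsilon x$, the first two terms on the second line of (\ref{witten}) add up to at most $C\epsilon x\abs{Z}^2$ in absolute value. Since $\abs{\Ncal} \leq C\epsilon x$ and $K \geq x/4$, the third is at most $C\epsilon x^{1/2}\abs{Z}\lvert \Dhat \Psi \rvert_K$.

Next, from $\Psi=\phi F^{-1}$ we get $\nhat_j\Psi=(\nhat_j\phi)F^{-1}-\Psi A(d\Phi\,e_j)$. Because $\gab_aA_a=0$, it follows that
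\[
\Dhat \Psi=(\Dhat \phi)F^{-1}-\Psi_aA_a=(\Dhat \phi)F^{-1}-Z_aA_a.
\]
By (\ref{Aest}), then, $\lvert \Dhat \Psi \rvert_K \leq 2\lvert \Dhat \phi \rvert+C\epsilon x^{1/2}\abs{Z}$. So far we have shown
\begin{equation}
\label{sofar}
\dv B \geq \tfrac{x}{4}\lvert \nhat \Psi \rvert^2+\tfrac{1}{4}\big(R[g]+n(n-1)\big)\abs{\Psi}_K^2-C\epsilon x\abs{Z}^2-C\lvert \Dhat \phi \rvert^2.
\end{equation}

It remains to extract $\abs{Z}^2$ from the first term. In the square of (\ref{nhatPsi}) the cross term is $(\nabla_j\Psi,iY_j)$, which by (\ref{dbalance}) equals $(\nabla_j\Psi,i\gamma_j\Psi)=\frac{1}{2}\dv J$. Thus
\[
\lvert \nhat \Psi \rvert^2=\abs{\nabla \Psi}^2+\tfrac{1}{4}\abs{Z}^2+\tfrac{1}{2}\dv J.
\]
The gradient of $x \circ \Phi$ is $-xV^{-1}w_a\,d\Phi^*f_a$, and $\langle J,d\Phi^*f_a \rangle=\pi_a$, so
\[
x\dv J=\dv(xJ)+xV^{-1}w_a\pi_a.
\]
Using $\abs{w}<V$, Lemma \ref{algebra}(ii), and $\frac{1}{4}-\frac{1}{2\sqrt{6}}>\frac{1}{25}$, we obtain
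\[
x\lvert \nhat \Psi \rvert^2 \geq x\abs{\nabla \Psi}^2+\tfrac{x}{25}\abs{Z}^2+\tfrac{1}{2}\dv(xJ).
\]
Inserting this in (\ref{sofar}) and requiring $C\epsilon \leq 1/200$ proves the proposition.
\end{proof}

\section{Proof of the main theorem and its corollary}

\subsection*{Proof of Theorem \ref{mainthm}}
Take $\epsilon$ as in Proposition \ref{calib} and let $(M,g) \in \PM[\gbar]$. The end of $M$ is simply connected, so there we have the standard isometry $I: \Sbar \to S$, recalled in Appendix \ref{bdyapp}. Let $\phi_*$ be a smooth section of $\Hom(\C^d,S)$ that equals $IF$ near infinity and vanishes near $\partial M$. From $\Dhat F=0$, the bound $\abs{F}+\lvert \nhat F \rvert \leq CV^{1/2}$, and (\ref{nhatI}), we see that $\Dhat \phi_*=O(V^{1/2-\tau})$. The volume element of the end is comparable to $V^{n-2}dV$ times that of the sphere, and $2\tau>n$, so $\Dhat \phi_* \in L^2$.

We first correct $\phi_*$ to a solution of the Witten equation. Let $M_r \subset M$ be the compact region cut off by $\{V=r\}$. On a compact connected spin manifold with boundary and inward unit normal $\nu$, the condition
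\begin{equation}
\label{bc}
i\gamma(\nu)\psi=-\psi
\end{equation}
is elliptic for $D$, and for $\lambda \geq 0$ the equation $(D-i\lambda)\psi=\zeta$ has a unique solution satisfying it, smooth when $\zeta$ is (see Section 2 of \cite{Baer}). Let $\psi_r$ solve $\Dhat \psi_r=-\Dhat \phi_*$ on $M_r$ subject to (\ref{bc}). Green's formula gives
\[
\int_{M_r}(i\Dhat \psi_r,\psi_r)=\frac{n}{2}\int_{M_r}\abs{\psi_r}^2+\frac{1}{2}\int_{\partial M_r}\abs{\psi_r}^2,
\]
so $\norm{\psi_r}_{L^2} \leq \frac{2}{n}\lVert \Dhat \phi_* \rVert_{L^2}$. By elliptic estimates a subsequence converges smoothly on compact sets to some $\psi \in L^2$. Then $\phi:=\phi_*+\psi$ satisfies $\Dhat \phi=0$ on $M$ and (\ref{bc}) on $\partial M$.

We cannot apply Proposition \ref{calib} to $\phi$ directly, since $\phi$ need not be injective. Choose compactly supported cutoff functions $0 \leq \chi_p \leq 1$, with uniformly bounded gradients, equal to $1$ on the members of an exhaustion of $M$. Then $\Dhat(\phi_*+\chi_p\psi) \to 0$ in $L^2$ as $p \to \infty$, and $\phi_*+\chi_p\psi=IF$ outside a compact set $L_p$. Pick finitely many compactly supported spinors $s_1,\dots,s_N$ that satisfy (\ref{bc}) on $\partial M$ and have no common zero in $L_p$. Let $\xi_p$ be the section of $\Hom(\C^d,S^{\oplus Nd})$ sending $z$ to the list of all products $z^ks_l$. Then $\xi_p^*\xi_p$ is $\sum_l\abs{s_l}^2$ times the identity. Consequently, for every $\delta_p>0$,
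\[
\phi_p:=(\phi_*+\chi_p\psi) \oplus \delta_p\xi_p
\]
is injective everywhere and satisfies (\ref{bc}) on $\partial M$. We take $\delta_p$ so small that $\delta_p\xi_p \to 0$ in both $C^1$ and $H^1$. In particular $\Dhat \phi_p \to 0$ in $L^2$.

Let $\Phi_p$, $\Psi_p$, $Z_p$, and $Q_p$ be the objects associated to $\phi_p$ in Section 2. Near infinity $\phi_p=IF \oplus 0$, so there Lemma \ref{center} shows that $\Phi_p$ is the given identification of the ends and that $\Psi_p=I \oplus 0$. By (\ref{fluxinf}), the flux of $Q_p$ through $\{V=r\}$ tends to $\frac{d}{2}(n-1)\omega_{n-1}\Ecal[g]$. On $\partial M$ the section $\Psi_p$ inherits (\ref{bc}), so (\ref{fluxbdy}) and $H \leq n-1$ give $\langle Q_p,\nu \rangle \geq 0$. Integrating Proposition \ref{calib} over $M_r$ and letting $r \to \infty$, we arrive at
\begin{equation}
\label{final}
\frac{d}{2}(n-1)\omega_{n-1}\Ecal[g] \geq \frac{1}{200}\int_M (x \circ \Phi_p)\left(\abs{\nabla \Psi_p}^2+\abs{Z_p}^2\right)-C\int_M\lvert \Dhat \phi_p \rvert^2.
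\end{equation}
Letting $p \to \infty$ yields $\Ecal[g] \geq 0$.

Suppose now that $\Ecal[g]=0$, and let $O \subset M$ be the open set on which $\phi$ is invertible. It does not meet $\partial M$, where by (\ref{bc}) the image of $\phi$ lies in a subspace of dimension $d/2$. It is also nonempty. Otherwise $\abs{\psi}$ would, near infinity, be at least the smallest singular value of $F$, hence at least $\frac{1}{4}V^{-1/2}$, and this function is not in $L^2$.

On $O$ the section $\phi$ determines its own $\Phi$, $\Psi$, and $Z$. Since $\phi_p^*\phi_p \to \phi^*\phi$ in $C^1_{loc}$, Lemma \ref{center} shows that $\Phi_p \to \Phi$ in $C^1_{loc}(O)$. Hence the first integrand in (\ref{final}) converges on $O$ to $(x \circ \Phi)(\abs{\nabla \Psi}^2+\abs{Z}^2)$. By Fatou's lemma $\nabla \Psi=0$ and $Z=0$ on $O$. Thus $\Psi$ has locally constant singular values, and by Lemma \ref{algebra}(i) the map $\Phi$ is a local isometry on $O$.

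If $O \neq M$, there is a path of finite length that lies in $O$ except for its final point. Its image under $\Phi$ also has finite length, so stays in a compact subset of $N$. Along the path, therefore, the smallest singular value of $\phi=\Psi F(\Phi)$ is bounded away from zero. Then the final point belongs to $O$ as well, a contradiction. Hence $O=M$, the boundary is empty, and $\Phi$ is a local isometry from the complete manifold $M$ to the simply connected manifold $N$. It is therefore an isometry. \qed

\subsection*{Proof of Corollary \ref{maincor}}
The existence of the filling is known (\cite{ACD}, \cite{ACD2}). We recall how to obtain it in the form (\ref{round}) from Lee's extension \cite{Lee} of the theorem of Graham and Lee \cite{GL}. Let $G_0$ be a smoothly conformally compact Einstein metric of nonpositive sectional curvature in dimension at least $4$, with smooth defining function $\rho$. By Theorem A of \cite{Lee}, every boundary metric sufficiently close in $C^{2,\alpha}$ to that of $\rho^2G_0$ represents the conformal infinity of an Einstein metric $G$, conformally compact of class $C^{2,\alpha}$. The proof there is by the inverse function theorem in a fixed elliptic gauge. So $G$ is locally unique in that gauge, it is smooth in the interior for smooth data, and $\rho^2G \to \rho^2G_0$ in $C^{2,\alpha}$ as the boundary metrics converge.

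We apply this to the hyperbolic metric $G_0=x_0^{-2}(dt^2+\sigma_0)$ on $S^1 \times N$, with $\rho=x_0$ and boundary metric $dt^2+h$. The construction can be carried out equivariantly under the rotations and reflections of $S^1$, so by local uniqueness $G$ is invariant under them. Thus $G=V^2dt^2+\gbar$, with $(\gbar,V)$ solving (\ref{static}). Here $x_0V$ is close to $1$ and $x_0^2\gbar$ is close to $\sigma_0$ in $C^{2,\alpha}(\overline{N})$. Setting $x:=V^{-1}$ and $\sigma:=V^{-2}\gbar$, we get an $\epsilon$-round filling of $h$ once $h$ is close enough to the round metric.

For data as in the corollary we have $R[g]+n(n-1)=2\mu+\abs{k}^2 \geq 0$, so Theorem \ref{mainthm} applies. In the case of equality $g$ is isometric to $\gbar$, whose scalar curvature is $-n(n-1)$, and this forces $\mu=0$ and $k=0$. \qed

\appendix

\section{The twisted Witten identity}
\label{witapp}

Here we verify (\ref{witten}). On $\Hom(\Phi^*\Sbar,S^{\oplus m})$ define
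\[
\nabla'_jP:=\nabla_jP-\tfrac{i}{2}P\gab(d\Phi\,e_j),
\]
so that $\nhat_j=\nabla'_j+\frac{i}{2}\gamma_j$ and left Clifford multiplication is $\nabla'$-parallel. By (\ref{static2}),
\[
\nabla_XK+\tfrac{i}{2}\big(\gab(X)K+K\gab(X)\big)=-i\gab(\nabla_Xw-VX)=\Ncal(X),
\]
and therefore
\[
e_j(P,P')_K=(\nabla'_jP,P')_K+(P,\nabla'_jP')_K+(P\Ncal(d\Phi\,e_j),P').
\]
At a point where the frame $\{e_j\}$ has vanishing covariant derivative, it follows that
\[
\dv B=(\gamma_{jk}\nabla'_j\nhat_k\Psi,\Psi)_K+(\gamma_{jk}\nhat_k\Psi,\nabla'_j\Psi)_K+(\gamma_{jk}\nhat_k\Psi\,\Ncal(d\Phi\,e_j),\Psi).
\]
In the first two terms we may replace $\nabla'_j$ by $\nhat_j$. The two corrections cancel, because $i\gamma_j$ is self-adjoint and $\gamma_{jk}\gamma_j=(n-1)\gamma_k=-\gamma_j\gamma_{jk}$. The second term is then $\lvert \nhat \Psi \rvert_K^2-\lvert \Dhat \Psi \rvert_K^2$.

For the first term, the curvature of $\nhat$ acts on $\Psi$ by
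\[
\left(R^S_{jk}-\tfrac{1}{2}\gamma_{jk}\right)\Psi-\Psi W_{ab}\langle d\Phi\,e_j,f_a \rangle \langle d\Phi\,e_k,f_b \rangle,
\]
where $R^S$ is the curvature of $S$. Since $\gamma_{jk}R^S_{jk}=\frac{1}{2}R[g]$ and $\gamma_{jk}\gamma_{jk}=-n(n-1)$,
\[
\gamma_{jk}\nhat_j\nhat_k\Psi=\tfrac{1}{4}\big(R[g]+n(n-1)\big)\Psi-\tfrac{1}{2}\gamma(d\Phi^*f_a)\Psi_bW_{ab}.
\]
Pairing with $\Psi$ produces the third and fourth terms of (\ref{witten}).

In the last term we write $\gamma_{jk}\nhat_k=\nhat_j+\gamma_j\Dhat$. The part involving $\Dhat$ is $-(\Dhat \Psi,\Psi_a\Ncal_a)$. This equals $-(\Dhat \Psi,Z_a\Ncal_a)$, because $\gab_a\Ncal_a=iV\tr T=0$.

\section{The boundary terms}
\label{bdyapp}

\subsection*{At infinity}
On the end let $E$ be the positive $\gbar$-self-adjoint endomorphism with $g(E\cdot,E\cdot)=\gbar$, so that $E=1-\frac{1}{2}\eta+O(\abs{\eta}^2)$. It lifts to an isometry $I: \Sbar \to S$ satisfying $\gamma(EX)I=I\gab(X)$. Take $\Phi$ to be the identity, $\Psi=I$, and $e_j=Ef_j$, and write $\gab_{kl}:=\gab_k\gab_l+\delta_{kl}$. To first order in $\eta$, the connection forms of $\{e_k\}$ and $\{f_k\}$ differ in the direction $f_j$ by $\frac{1}{2}(\nabla_k\eta_{jl}-\nabla_l\eta_{jk})$. Also $Y_j=I\gab(f_j-Ef_j)$. Hence
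\begin{equation}
\label{nhatI}
\nhat_jI=\tfrac{1}{4}I\left(\nabla_k\eta_{jl}\,\gab_{kl}+i\eta_{jl}\gab_l\right)+O(V^{-2\tau}).
\end{equation}
Odd products of Clifford generators have zero trace, and $\tr(\gab_{sj}\gab_k\gab_l)=d(\delta_{sl}\delta_{jk}-\delta_{sk}\delta_{jl})$. Therefore $J=0$ and
\begin{equation}
\label{fluxinf}
Q_s=\tfrac{d}{4}\left[V(\nabla_j\eta_{js}-\nabla_s\eta_{jj})+\eta_{jj}w_s-\eta_{sj}w_j\right]+O(V^{1-2\tau})=\tfrac{d}{4}\mathbb{U}_s+O(V^{1-2\tau}).
\end{equation}
The area of $\{V=r\}$ is $O(r^{n-1})$, so the remainder contributes $O(r^{n-2\tau}) \to 0$ to the flux. So does the difference between computing the flux with $g$ and with $\gbar$.

\subsection*{On the inner boundary}
Suppose that $i\gamma(\nu)\Psi=-\Psi$ along $\partial M$, and let $j$ range over directions tangent to $\partial M$. Set
\[
b:=(\gamma(\nu)\gamma_j\nabla'_j\Psi,\Psi)_K.
\]
Differentiating the boundary condition gives $i\gamma(\nu)\nabla'_j\Psi=-\nabla'_j\Psi-i\gamma(\nabla_j\nu)\Psi$. The self-adjoint operator $i\gamma(\nu)$ anticommutes with $\gamma(\nu)\gamma_j$, and $\gamma_j\gamma(\nabla_j\nu)=-H$. Thus
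\[
b=(\gamma(\nu)\gamma_j\,i\gamma(\nu)\nabla'_j\Psi,\Psi)_K=-b-H\abs{\Psi}_K^2.
\]
Moreover $\langle B,\nu \rangle=b-\frac{n-1}{2}(i\gamma(\nu)\Psi,\Psi)_K$ and $\langle J,\nu \rangle=-\abs{\Psi}^2$. We conclude that
\begin{equation}
\label{fluxbdy}
\langle Q,\nu \rangle=\tfrac{1}{2}(n-1-H)\abs{\Psi}_K^2+\tfrac{1}{8}x\abs{\Psi}^2.
\end{equation}

\end{document}
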